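\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{\mathcal F}
\newcommand{\bA}{\mathbf A}
\newcommand{\sH}{\mathsf H}
\newcommand{\mc}{\mathcal}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\ssl}{\mathfrak{sl}}

\begin{document}
\title{Quantum $\ssl(m|n)$ KdV and the ODE/IM correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the ODE/IM correspondence for the even $Q$-operators of the quantum KdV model attached to affine $\ssl(m|n)$, $m>n\ge1$, with generic parameters. On every level, the eigenvalues are connection coefficients of a perturbed confluent hypergeometric operator with apparent singularities. The proof writes the $Q$-operators as traces over Jack polynomials and diagonalizes them by functionals which annihilate twisted commutators.
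\end{abstract}

\maketitle

\section{Introduction}
The ODE/IM correspondence predicts that the eigenvalues of Baxter's $Q$-operators in a conformal field theory are spectral determinants of ordinary differential operators. It was discovered in \cite{DT} for the vacuum of the quantum KdV model of \cite{BLZ1}. Excited states are expected to arise by adding apparent singularities to the vacuum operator \cite{BLZ2}, and \cite{FF} extends this prediction to affine Lie algebras. For results on the KdV model itself see \cite{CM}, \cite{MR}.

Our subject is the case of affine Lie superalgebras. The basic example is $\ssl(2|1)$. It was observed in \cite{S}, \cite{DDT} that the spectral determinants of
\begin{align}\label{ddt}
-\frac{d^2}{dx^2}+x^{2M}+\alpha x^{M-1}+\frac{\ell(\ell+1)}{x^2}
\end{align}
obey functional relations of this type. Bazhanov and Tsuboi \cite{BT} constructed the $Q$-operators of the corresponding field theory and proposed that these determinants are their vacuum eigenvalues. In other ranges of $M$, the same equation governs the quantum AKNS hierarchy \cite{FaL} and, with apparent singularities, the staggered six-vertex model \cite{BKKL}. To our knowledge these identifications, even for the vacuum, rest on functional relations, assumed analytic properties and low order checks. The recent works \cite{T} on another superalgebra and \cite{P} on $\mc W_{1+\infty}$ likewise test the correspondence rather than prove it.

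\medskip

We take our key idea from Feigin, Jimbo, Miwa and Mukhin \cite{FJMM1}. There, matrix elements of $L$ operators are placed in a bimodule over a shuffle algebra, and the Bethe equations say that an evaluation functional annihilates twisted commutators. That paper uses this to diagonalize one Hamiltonian. We use it to compute traces over infinite dimensional auxiliary spaces, in three steps.

First, each coefficient of a $Q$-operator is a trace of a product of $L$ operators over a space of Jack polynomials. Bosonic and fermionic oscillators produce two different integral operators, both diagonal in the Jack basis.

Second, we insert a twist $q$ in the trace. The product of the twisted trace and an evaluation functional is cyclic, so we may conjugate the $L$ operators to a triangular form. The eigenvalue becomes a nested sum depending on the Bethe roots.

Third, as $q\to1$, the partial sums satisfy a three term recurrence, which is the Mellin transform of a differential equation. The Bethe equations provide a Darboux transformation which lowers its order to $m$.

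\medskip

The main result is Theorem \ref{main}: {\it for generic parameters, every joint eigenvalue of the even $Q$-operators on level $N$ consists of the connection coefficients of an equation
\begin{align*}
\Bigl(\prod_{a\ \rm even}(\theta+\mu_a)-y\prod_{a\ \rm odd}(\theta+\mu_a+\tfrac12)+\cdots\Bigr)\psi=Ey^g\psi,\qquad \theta=y\frac d{dy},
\end{align*}
where the dots stand for lower order terms with $N$ apparent singularities, counted with multiplicity.} For $\ssl(2|1)$ and $N=0$ this is the operator \eqref{ddt}.

We do not prove that every equation of this shape occurs, nor that the spectrum is simple. The odd $Q$-operators and the case $m=n$ are not treated.

\medskip

Several ingredients have precedents. Jack polynomials were applied to the vacuum Coulomb gas of type $\ssl_2$ in \cite{FLS}. Our Bethe equations and the Hamiltonian \eqref{ham} are those of the ILW hierarchy \cite{L}, \cite{FJM}, \cite{LV}, \cite{PW}. Formula \eqref{eig} is an instance of the $q$-character description of spectra, proved for quantum toroidal $\mathfrak{gl}_1$ in \cite{FJMM2}. The conjugating operator is defined as in \cite{ABRR}, and the Darboux transformation is modelled on bispectral duality \cite{W}, \cite{MTV}. None of these results is assumed: we rely only on the facts about Jack polynomials listed in Section \ref{jack sec}.

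In Section \ref{model sec} we define both sides and state the theorem. Section \ref{trace sec} contains the trace formula, Section \ref{bethe sec} the Bethe ansatz, and Section \ref{ode sec} the differential operators. Solutions of the Bethe equations are constructed in Appendix \ref{app}.

\section{Quantum $\ssl(m|n)$ KdV}\label{model sec}
In this section we introduce the $Q$-operators and the differential operators which describe their spectrum.

\subsection{Fock space}
Fix $m>n\ge1$ and put $r=m+n$. Declare $m$ elements of $\Z/r\Z$, including $0$, to be even, and the others to be odd. Fix $0<g<1$ and momenta $\mu_a\in\C$. We assume that $g$ and the $\mu_a-\mu_0$ $(a\neq0)$ are algebraically independent over $\Q$. Set $\omega=e^{\pi ig}$ and
\begin{align*}
(\ka_a,u_a)=\begin{cases}(g,\ \mu_a)&(a\text{ even}),\\ (1-g,\ \mu_a+g-\frac12)&(a\text{ odd}),\end{cases}
\qquad \eta=\sum_a(1-\ka_a).
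\end{align*}
Note that $\eta\ge2-g>1$.

Let $V=\C[b^a_{-k}\mid a\in\Z/r\Z,\ k>0]$, graded by $\deg b^a_{-k}=k$. Put
\begin{align*}
\pi^a_k=k\,\partial/\partial b^a_{-k},\qquad b^a_k=\ka_a\pi^a_k,\qquad \Pi_k=\sum_a\pi^a_k .
\end{align*}
The space of states is $\F=\bigcap_k\ker\Pi_k$, the algebra of polynomials in the $b^a_{-k}-b^{a-1}_{-k}$. The dimension of its level $N$ component $\F_N$ is the number of $(r-1)$-tuples of partitions of total size $N$. The screening currents are
\begin{align*}
V_a(\alpha)=\ :\!e^{\varphi_a(\alpha)-\varphi_{a-1}(\alpha)}\!:\,,\qquad
\varphi_a(\alpha)=-i\mu_a\alpha+\sum_{k\ne0}\frac{b^a_{-k}}k e^{ik\alpha}.
\end{align*}
The non-zero entries of their Gram matrix are $C_{aa}=\ka_{a-1}+\ka_a$ and $C_{a,a+1}=C_{a+1,a}=-\ka_a$. The currents with $a\ne0$ define a corner vertex algebra \cite{BFM}, \cite{GR}.

\subsection{$Q$-operators}
For $a\ne0$ let $O_a$ have a basis $\ket l$, with $l\ge0$ for even $a$ and $l\in\{0,1\}$ for odd $a$. With $[l]=\sin\pi gl/\sin\pi g$, and with missing vectors set to zero, define
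\begin{align*}
\mathbf n_a\ket l=l\ket l,\qquad c_a^+\ket l=[l+1]\ket{l+1},\qquad c^-_a\ket l=\ket{l-1}.
\end{align*}
On $\bigotimes_{a\ne0}O_a$ put $c_0^+=\omega^{\sum\mathbf n_a}$, $c_0^-=1$ and $\mc E_a=c^+_{a-1}c^-_a$. Let $\langle X\rangle=\Tr(t^{\mathbf n}X)/\Tr(t^{\mathbf n})$, where $t^{\mathbf n}=\prod t_a^{\mathbf n_a}$ and $t_a=e^{2\pi i(\mu_a-\mu_0)}$. It is understood as a rational function of the $t_a$. Define
\begin{align}\label{Ad}
\bA_d=\sum_{a_1,\dots,a_{rd}}\langle\mc E_{a_1}\cdots\mc E_{a_{rd}}\rangle
\int\prod_{i<j}\Bigl|2\sin\frac{\alpha_i-\alpha_j}2\Bigr|^{C_{a_ia_j}}
:\!\prod_iV_{a_i}(\alpha_i)\!:\prod_i\frac{d\alpha_i}{2\pi},
\end{align}
integrated over $0<\alpha_1<\dots<\alpha_{rd}<2\pi$. This is the oscillator trace of a path ordered exponential, as in \cite{BLZ1}, \cite{BT}, written in normally ordered form. We take it as the definition, and set
\begin{align*}
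\bA^0(E)=\sum_{d\ge0}(E/\gamma)^d\bA_d,\qquad
\gamma=\frac{(\omega^{1/2}\Gamma(g))^{n-m}}{(\omega^{-1}-\omega)^{m-1}(2\pi)^n}.
\end{align*}
For any even $o$, cyclic relabelling gives an operator $\bA^o(E)$ on $\F$.

The integrals converge absolutely. Indeed, only words containing each letter $d$ times contribute. Write $\Delta(z)=\prod_{i<j}(z_i-z_j)$. By the Cauchy determinant, for $0<\ka<1$,
\begin{align}\label{cauchy}
|\Delta(z)\Delta(w)|^\ka\prod_{i,j}|z_i-w_j|^{-\ka}\le\sum_{\sigma\in\mathfrak S_d}\prod_i|z_i-w_{\sigma(i)}|^{-\ka}.
\end{align}
The Fourier coefficients of $|1-z|^{-\ka}$ are $O(|k|^{\ka-1})$. Hence the resulting cyclic convolutions are finite, because $\eta>1$.

\subsection{Differential operators}
Put $\theta=y\,d/dy$ and
\begin{align*}
A(x)=\prod_{a\ \rm even}(x+\mu_a),\qquad B(x)=\prod_{a\ \rm odd}(x+\mu_a+\tfrac12).
\end{align*}
Let $P(y)$ be a polynomial of degree $N$ with $P(0)\ne0$. Consider
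\begin{align}\label{L}
L=A(\theta)-yB(\theta)+\sum_{i=0}^{m-2}v_i(y)\theta^i,\qquad v_{m-2}=(m\theta^2-g\theta)\log P,
\end{align}
where the $v_i$ are rational, vanish at $0$, are bounded at $\infty$, and have poles only at zeros of $P$. We call $L$ a {\it monodromy free operator of level $N$} if, for every $E$, all solutions of $L\psi=Ey^g\psi$ are meromorphic on the universal cover of $\C^\times$.

For even $o$ there is a unique solution $\psi_o(y;E)=y^{-\mu_o}(1+\cdots)$, where the dots form a power series in $y$ and $Ey^g$. Its connection coefficient is
\begin{align}\label{D}
\mathsf D_{L,o}(E)=\lim_{y\to+\infty}\psi_o(y;E)/\psi_o(y;0).
\end{align}

\begin{thm}\label{main}
The operators $\bA^o(E)$ preserve $\F_N$ and commute. There are $\dim\F_N$ monodromy free operators $L_i$ of level $N$, and a basis of $\F_N$, such that each $\bA^o(E)$ is triangular with diagonal entries $\mathsf D_{L_i,o}(E)$. These limits exist and are entire in $E$.
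\end{thm}

For example, let $(m|n)=(2|1)$, with $2$ odd. Put $M=2/g-1$, $y=gx^{M+1}$, and write $\psi=x^{-1/2}y^{-(\mu_0+\mu_1)/2}e^{y/2}\Psi$. Then $\Psi$ is an eigenfunction of \eqref{ddt} with the additional potential $-2\partial_x^2\log P(gx^{M+1})$. The eigenvalue is $-4g^{g-2}E$, and
\begin{align*}
\alpha=(M+1)(2\mu_2-\mu_0-\mu_1),\qquad \ell+\tfrac12=(\mu_1-\mu_0)/g .
\end{align*}
In this case \eqref{D} is the spectral determinant of the radial problem.

\section{Traces over Jack polynomials}\label{trace sec}
In this section we identify the $Q$-operators with transfer matrices.

\subsection{Jack polynomials}\label{jack sec}
For $\la_1\ge\dots\ge\la_d$ in $\Z$, let $P_\la(z_1,\dots,z_d)$ be the monic Jack Laurent polynomial with parameter $1/g$. Put $x_i=\la_i+g(d-i)$ and $\delta(z)=\Delta(z)^g$. We use the following facts from \cite[Chapter VI]{M}.

The function $\delta P_\la$ is an eigenfunction, with eigenvalue $\sum x_i^2$, of
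\begin{align*}
\sH_d=\sum_i(z_i\partial_{z_i})^2+2g(1-g)\sum_{i<j}\frac{z_iz_j}{(z_i-z_j)^2}.
\end{align*}
The elementary symmetric polynomials act by the Pieri rule
\begin{align}\label{pieri}
e_kP_\la=\sum_{|I|=k}\ \prod_{i<j,\ i\notin I,\ j\in I}\rho(x_i-x_j)\,P_{\la+1_I},\qquad
\rho(x)=\frac{(x-g)(x+g-1)}{x(x-1)}.
\end{align}
Let $dw$ be the normalized Haar measure on the torus divided by $d!$. The $P_\la$ are orthogonal for $|\Delta(w)|^{2g}dw$. Let $\Gamma^\ka(u)$ be the diagonal operator
\begin{align*}
\Gamma^\ka(u)P_\la=\prod_i\frac{\Gamma(x_i+u+\ka)}{\Gamma(x_i+u+1)}\,P_\la,
\end{align*}
and put $\Gamma_a=\Gamma^{\ka_a}(u_a)$. The Cauchy identity and the norm formula give
\begin{align}\label{K}
\int K(z,w)P_\la(w)|\Delta(w)|^{2g}dw=\frac{\Gamma^g(0)P_\la(z)}{\Gamma(g)^{d}},\qquad K=\prod_{i,j}(1-z_i/w_j)^{-g}.
\end{align}

We also need the integral formula of \cite[Section 6]{OO}. For $0<z_1<\dots<z_d$ and large $\operatorname{Re}c$, it reads
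\begin{multline}\label{OO}
\int_{0<w_1<z_1<\dots<w_d<z_d}P_\la(w)|\Delta(w)|\prod_{i,j}|z_i-w_j|^{g-1}\prod_jw_j^{c-1}dw_j\\
=|\Delta(z)|^{2g-1}P_\la(z)\prod_i\mathrm B(x_i+c,g)\,z_i^{c+g-1},
\end{multline}
where $\mathrm B$ is the beta function. The cited formula, with one variable set to zero, is the case $c\in g+\Z$. The general case follows, because after division by $\prod z_i^c$ both sides are bounded in a half plane, and a bounded holomorphic function there cannot vanish on an arithmetic progression unless it is zero.

\subsection{Oscillator kernels}
Let $z_i=e^{i\alpha_i}$ be distinct and let $w_j=e^{i\beta_j}$, with angles in $[0,2\pi)$. Put $t=e^{2\pi i\mu}$ and
\begin{gather*}
h(s)=\sharp\{j\mid\beta_j\ge s\}-\sharp\{i\mid\alpha_i\ge s\},\qquad h_j=h(\beta_j),\\
\bar h=\int_0^{2\pi}h(s)\,ds=\sum_j(\beta_j-\alpha_j).
\end{gather*}

\begin{lem}\label{even}
Let $\Omega=(1-t)\sum_{l\ge0}t^l\prod_j(1-\omega^{2(l+h_j)})$, continued rationally in $t$. Then
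\begin{align*}
\int\Omega\,e^{i\mu\bar h}K(z,w)P_\la(w)|\Delta(w)|^{2g}dw=\Gamma(g)^{-d}\,\Gamma^g(\mu)P_\la(z).
\end{align*}
\end{lem}
\begin{proof}
We have
\begin{align*}
\Omega=(1-t)\sum_{I\subset\{1,\dots,d\}}\frac{(-1)^{|I|}\prod_{j\in I}\omega^{2h_j}}{1-t\omega^{2|I|}}.
\end{align*}
For integer $\mu$ this equals $1$, and the claim follows from \eqref{K}. So it is enough to show that the left side is holomorphic and bounded for large $\operatorname{Re}\mu$.

The $l$-th term of $\Omega$ vanishes unless $l+h\ge0$ everywhere, and $t^le^{i\mu\bar h}=\exp(i\mu\int(l+h))$. This gives a bound for $\operatorname{Im}\mu\ge1$. For $\operatorname{Im}\mu\le-1$, replace $\sum_{l\ge0}$ by $-\sum_{l<0}$. Now only terms with $l+h\le-1$ survive, and we again get a bound. In the remaining strip, the left side is bounded away from its possible simple poles at $\mu+kg\in\Z$, $1\le k\le d$.

The residue at $\mu+kg=J$ comes from the subsets with $|I|=k$. For $w=e^{i\beta}$ and $\zeta=e^{i\beta'}$ we have
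\begin{align*}
|1-w/\zeta|^{2a}e^{2\pi ia[\beta'>\beta]}=e^{\pi ia}(1-w/\zeta)^{2a}e^{ia(\beta'-\beta)} .
\end{align*}
Hence, as a function of the variables $w_I$, the integrand of the residue is proportional to
\begin{align*}
|\Delta(w_I)|^{2g}P_\la(w)\prod_{j\in I}\Bigl(w_j^J\prod_i(1-w_j/z_i)^{-g}\prod_{j'\notin I}(1-w_j/w_{j'})^{2g}\Bigr).
\end{align*}
For large $J$ it has only positive Fourier modes under simultaneous rotation of the $w_I$. So the residue vanishes.
\end{proof}

\begin{lem}\label{odd}
Let $\Omega'=(1+t)^{-1}\sum(t\omega^d)^l$, summed over those $l\in\{0,1\}$ for which $0\le l+h\le1$. Then
\begin{multline*}
\int\Omega'\,e^{i(\mu+gd/2)\bar h}\prod_{i,j}|z_i-w_j|^{g-1}P_\la(w)|\Delta(w)|\,dw\\
=\Bigl(\frac{\omega^{1/2}\Gamma(g)}{2\pi}\Bigr)^d|\Delta(z)|^{2g-1}\,\Gamma^{1-g}(\mu+g-\tfrac12)P_\la(z).
\end{multline*}
\end{lem}
\begin{proof}
Put $c=\mu+\frac12$ and $\sh x=2\sinh(x/2)$. In logarithmic coordinates, \eqref{OO} becomes
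\begin{multline*}
\int P_\la(e^\beta)\prod_{i<j}\sh(\beta_j-\beta_i)\prod_{i,j}|\sh(\alpha_i-\beta_j)|^{g-1}e^{(\mu+gd/2)\sum(\beta_j-\alpha_j)}d\beta\\
=P_\la(e^\alpha)\prod_{i<j}\sh(\alpha_j-\alpha_i)^{2g-1}\prod_i\mathrm B(x_i+c,g),
\end{multline*}
integrated over $\beta_1<\alpha_1<\dots<\beta_d<\alpha_d$. Take $\alpha_j\in(0,2\pi)$ and rotate $\alpha$ to $i\alpha$. The contours of $\beta_2,\dots,\beta_d$ rotate as well, and $\beta_1$ runs over a horizontal ray ending at $i\alpha_1$.

For $\operatorname{Re}\beta_1<0$ the integrand is holomorphic in $\beta_1$, and it gains the factor $e^{2\pi ic}=-t$ under $\beta_1\mapsto\beta_1+2\pi i$. So replacing the ray by the segment $[i\alpha_1-2\pi i,\,i\alpha_1]$ multiplies the integral by $1+t^{-1}$. The parts of this segment which are translates of the other contours contribute zero, by antisymmetry. There remains the segment $[i\alpha_0,i\alpha_1]$, where $\alpha_0=\alpha_d-2\pi$.

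Now use $\sh(ix)=2i\sin(x/2)$. The left side acquires $i^{gd}=\omega^{d/2}$ more than the right side. Thus the trigonometric integral over $\alpha_{j-1}<\beta_j<\alpha_j$ equals
\begin{align*}
\omega^{-d/2}(1+t^{-1})|\Delta(z)|^{2g-1}P_\la(z)\prod_i\mathrm B(x_i+c,g).
\end{align*}
Finally, reduce $\beta_1$ modulo $2\pi$. The domain becomes the support of $\Omega'$, and $\sum(\beta_j-\alpha_j)$ becomes $\bar h+2\pi(l-1)$. Since $e^{2\pi i(\mu+gd/2)}=t\omega^d$, the lemma follows for large $\operatorname{Re}\mu$, and then by analytic continuation.
\end{proof}

\subsection{Transfer matrices}
For even $o$, let $W$ be the span of the $P_\la$ in $d$ variables, with the weights shifted to $x_i=\la_i+g(d-i)-\mu_o$. The power sums $p_k$ $(k\ne0)$ and the $\Gamma_a$ act on $W$. Define the $L$ operators and the transfer matrix by
\begin{gather}
\mc L_a=\exp\Bigl(\sum_{k>0}\frac{b^a_{-k}}k\ad p_k\Bigr)\exp\Bigl(-\sum_{k>0}\frac{b^a_k}k\ad p_{-k}\Bigr)\Gamma_a,\notag\\
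G^o_d(q)=\Tr_W\bigl(q^{|\la|}\mc L_0\mc L_1\cdots\mc L_{r-1}\bigr).\label{G}
\end{gather}
The operator $\Gamma_o$ kills $P_\la$ if $\la_d<0$, and the Pieri coefficients are bounded. So each matrix element of \eqref{G} is a sum over $\la_d\ge-C$ with terms $O(q^{|\la|}\prod(1+|\la_i|)^{-\eta})$. Thus $G^o_d(q)$ is a degree preserving operator on $V$, continuous for $0<q\le1$.

\begin{prop}\label{trace}
We have $\bA^o(E)=\sum_dE^dG^o_d(1)$.
\end{prop}
\begin{proof}
By cyclicity and translation we may take $o=0$ and $\mu_0=0$. Represent $\Gamma_0$ by \eqref{K}, and the other $\Gamma_a$ by Lemmas \ref{even} and \ref{odd}, with variables $(z,w)=(z^{(a)},z^{(a+1)})$. Then the trace is the integral of the cyclic product of the kernels. To justify this, replace $K(z,w)$ by $K(\e z,w)$ in $\Gamma_0$, expand it by the Cauchy identity, and integrate termwise. Then let $\e\to1$, using $|1-\e z|\ge\sqrt\e\,|1-z|$ and \eqref{cauchy}.

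It remains to compare this integral with \eqref{Ad}. The operator $\ad p_k$ multiplies a kernel by $p_k(z)-p_k(w)$. This produces the currents $V_a$ at the points $z^{(a)}$. Next,
\begin{align*}
K=\omega^{d/2-\sum h_j}\,e^{igd\bar h/2}\prod_{i,j}|z_i-w_j|^{-g}.
\end{align*}
So the kernel at an even $a\ne0$ has the weight
\begin{align*}
\omega^{d/2}(\omega^{-1}-\omega)^d\,(1-t_a)\sum_l(t_a\omega^d)^l\prod_j[l+h_j].
\end{align*}
The moduli multiply to the sine factors of \eqref{Ad}. The factors $e^{igd\bar h/2}$ cancel, because the height functions $h^{(a)}$ of the $r$ kernels add up to zero.

Regard $l_a+h^{(a)}(s)$ as the value of $\mathbf n_a$ at the angle $s$. Then the products $\prod_j[l+h_j]$ and the condition in $\Omega'$ are the matrix elements of the $c^\pm_a$, $a\ne0$. The remaining phases $\omega^{d\sum l_a-\sum_jh_j^{(0)}}$ are those of $c_0^+$, since $h^{(0)}=-\sum_{a\neq0}h^{(a)}$. Collecting the constants gives $\bA_d=\gamma^dG_d^0(1)$.
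\end{proof}

\section{Bethe ansatz}\label{bethe sec}
In this section we construct eigenvectors of $G^o_d(q)$ for $0<q<1$.

\subsection{Generic weights}
Formula \eqref{pieri} defines operators $p_k$ on the span of symbols $\ket X$, where $X$ runs over a generic coset of $\Z^M$ in $\C^M$. Put $H\ket X=\sum X_i^2\ket X$, and define $\Gamma^\ka(u)$ as before. The entries of $p_k$ are rational in $X$. They are invariant under translation of $X$ and under $g\mapsto1-g$. Moreover, the weights of Jack polynomials are Zariski dense. Hence the identities below, for $\ka\in\{g,1-g\}$ and any $u$, need only be checked on Jack polynomials with $\ka=g$ and $u=0$. They specialize to $W$, because $\rho(g)=0$ and no pole is met.

Call $s\in\C^N$ {\it admissible} if $s_i-s_j\notin\{0,\pm1,\pm g,\pm(1-g)\}$ for $i\ne j$, and $s_j+u_a\notin\{-1,-\ka_a\}$. Let $U$ be the span of the $\ket{s+1_I}$, $I\subset\{1,\dots,N\}$, regarded as a quotient of the span of $\ket{s+\Z^N_{\ge0}}$. The operators $p_k$ $(k>0)$, $H$ and $\Gamma_a$ act on $U$. We normalize $\Gamma_a$ by $\Gamma_a\ket s=\ket s$.

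On $W\otimes U$ define
\begin{align*}
\hat H&=H\otimes1+1\otimes H+2g(1-g)\sum_{k>0}k\,p_{-k}\otimes p_k,\\
\hat\Gamma_a&=\exp\Bigl(-\ka_a\sum_{k>0}\frac1k\ad p_{-k}\otimes\ad p_k\Bigr)(\Gamma_a\otimes\Gamma_a).
\end{align*}

\begin{lem}\label{kernel}
We have $[\hat H,\hat\Gamma_a]=0$. For $\Gamma=\Gamma^\ka(u)$ and $\ell_k=[H,p_k]/2k$, $k>0$, we have $[\ell_k,p_l]=lp_{k+l}$ and
\begin{align*}
[\ell_k,\Gamma]=\frac\ka2\sum_{l=1}^{k-1}[p_l,[p_{k-l},\Gamma]]-\Bigl(u+\frac\ka2\Bigr)[p_k,\Gamma]+\frac{(1-\ka)k}2(p_k\Gamma+\Gamma p_k).
\end{align*}
\end{lem}
\begin{proof}
By \eqref{K}, the kernel of $\delta\,\Gamma^g(0)\,\delta^{-1}$ in $M$ variables is proportional to
\begin{align*}
\mc K_M(Z,Z')=\delta(Z)\delta(Z')\prod_{i,j}(Z_j'-Z_i)^{-g}\prod_j(Z'_j)^g.
\end{align*}
Since $\Gamma^g(0)$ is diagonal, $\sH_M$ acts on $\mc K_M$ in the same way in $Z$ and in $Z'$. The exponential in $\hat\Gamma$ multiplies $\mc K_d(z,z')\mc K_N(t,t')$ by
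\begin{align*}
\prod_{i,j}\frac{(1-t_j/z_i)^g(1-t'_j/z'_i)^g}{(1-t'_j/z_i)^g(1-t_j/z'_i)^g}.
\end{align*}
The result is proportional to the expansion of $\mc K_{d+N}$ for $|t|,|t'|\ll|z|,|z'|$. The operator $\hat H$ is the expansion of $\sH_{d+N}$ in the same region. This proves the first claim.

After conjugation by $\delta$, we have $\ell_k=\sum_iZ_i^k(Z_i\partial_{Z_i}+k/2)$. This gives $[\ell_k,p_l]$. The kernel of $[\ell_k,\Gamma]$ is obtained by applying $\ell_k$ to $\mc K_M$ in both sets of variables and adding. The formula follows from
\begin{align*}
(Z^k-Y^k)\frac{Z+Y}{Z-Y}=Z^k+Y^k+2\sum_{l=1}^{k-1}Z^lY^{k-l}.
\end{align*}
Translation of $X$ by $u$ replaces $\ell_k$ by $\ell_k+up_k$, which accounts for the dependence on $u$.
\end{proof}

\subsection{Twisted commutators}
Define operators $\xi_j$ on $U$ by $\xi_j\ket{s+1_I}=0$ for $j\in I$, and otherwise by
\begin{align*}
\xi_j\ket{s+1_I}=\prod_{i<j}\rho\bigl(s_i+[i\in I]-s_j\bigr)\ket{s+1_{I\cup j}}.
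\end{align*}
Let $\mc O$ be the algebra they generate. It is the image of a shuffle algebra under evaluation at the subsets of $s$. Writing $\xi_I$ for the increasing product, we have
\begin{align*}
e_k=\sum_{|I|=k}\xi_I\prod_{i<j\text{ in }I}\rho(s_i-s_j)^{-1}.
\end{align*}
So $p_k\in\mc O$ for $k>0$. Put $\mathbf G=\Gamma_0\cdots\Gamma_{r-1}$ and
\begin{gather*}
f(x)=\prod_a\frac{\Gamma(x+u_a+\ka_a)}{\Gamma(x+u_a+1)},\qquad
\phi(x)=\frac{f(x+1)}{f(x)}=\frac{A(x+g)B(x)}{A(x+1)B(x+g)},\\
S(x)=\frac{\rho(x+1)}{\rho(x)}=\frac{(x-1)(x+g)(x+1-g)}{(x+1)(x-g)(x-1+g)}.
\end{gather*}
Then $\xi_i\xi_j=S(s_j-s_i)\xi_j\xi_i$ for $i\neq j$, and $\mathbf G\xi_j=\phi(s_j)\xi_j\mathbf G$.

The evaluation functional $\tau(X)$ is the coefficient of $\ket{s+(1,\dots,1)}$ in $X\ket s$. The following is the criterion of \cite{FJMM1} in our setting.

\begin{lem}\label{cyclic}
We have $\tau(\xi_jX)=q\,\tau(X\xi_j)$ for all $j$ and all $X\in\mc O\mathbf G$ if and only if
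\begin{align}\label{BAE}
q\,\phi(s_j)\prod_{i\ne j}S(s_j-s_i)=1,\qquad j=1,\dots,N.
\end{align}
\end{lem}
\begin{proof}
Only $X=\prod_{i\ne j}\xi_i\cdot\mathbf G$ gives a non-zero value. Move $\xi_j$ through it.
\end{proof}

For an admissible solution of \eqref{BAE}, define the Bethe vector
\begin{align*}
\Psi(s)=\tau(\mc X_0\cdots\mc X_{r-1})\in V_N,\qquad \mc X_a=\exp\Bigl(\sum_{k>0}\frac{b^a_{-k}}k\ad p_k\Bigr)\Gamma_a.
\end{align*}

\subsection{The Hamiltonian}
Set
\begin{align}\label{ham}
\mathbf H(q)={}&\sum_a\sum_{k,l>0}\bigl(b^a_{-k}b^a_{-l}\pi^a_{k+l}+\ka_ab^a_{-k-l}\pi^a_k\pi^a_l\bigr)-\sum_a\sum_{k>0}(2u_a+\ka_a)b^a_{-k}\pi^a_k\\
&-\sum_a\sum_{k>0}k(1-\ka_a)b^a_{-k}\Bigl(\pi^a_k+2\sum_{0\le c<a}\pi^c_k+\frac{2q^k}{1-q^k}\Pi_k\Bigr).\notag
\end{align}

\begin{prop}\label{Hprop}
We have $\Psi(s)\ne0$ and $\mathbf H(q)\Psi(s)=\sum_j(2s_j+1)\Psi(s)$.
\end{prop}
\begin{proof}
Let $p_k^{(a)}$ denote the insertion of $p_k$ just before $\mc X_a$, and $p^{(r)}_k$ its insertion at the end. Then $p_k^{(a)}-p_k^{(a+1)}=\pi^a_k$. Under $\tau$ we also have $p_k^{(0)}=q^kp_k^{(r)}$, by Lemma \ref{cyclic}. Therefore
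\begin{align}\label{insert}
p^{(a)}_k=-\frac{q^k}{1-q^k}\Pi_k-\sum_{0\le c<a}\pi^c_k .
\end{align}
In particular, $\tau(e_N\mathbf G)=1$ is obtained from $\Psi(s)$ by differentiation. So $\Psi(s)\ne0$.

Write $\mc X_a=e^Y\Gamma_ae^{-Y}$ with $Y=\sum_k b^a_{-k}p_k/k$. We have
\begin{align*}
e^{-Y}He^Y=H+2\sum_kb^a_{-k}\ell_k+\sum_{k,l}b^a_{-k}b^a_{-l}p_{k+l}.
\end{align*}
By Lemma \ref{kernel}, $[H,\mc X_a]$ is obtained by applying to $\mc X_a$ the $a$-th term of the first line of \eqref{ham}, plus $(1-\ka_a)\sum_kkb^a_{-k}(p_k^{(a)}+p_k^{(a+1)})$. Sum over $a$, substitute \eqref{insert}, and use $\tau([H,X])=\sum_j(2s_j+1)\tau(X)$.
\end{proof}

\subsection{Eigenvalues of transfer matrices}
Put
\begin{align*}
Q(x)=\prod_j(x-s_j),\qquad R(x)=\prod_j\rho(x-s_j)=\frac{Q(x-g)Q(x+g-1)}{Q(x)Q(x-1)}.
\end{align*}

\begin{thm}\label{bethe}
Let $s$ be an admissible solution of \eqref{BAE} with $0<q<1$. Assume that $2\sum_{j\in I}(s_j+\mu_o)\notin\Z+g\Z$ for all non-empty $I$. Then $\Psi(s)$ is an eigenvector of $G^o_d(q)$ with the eigenvalue
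\begin{align}\label{eig}
\La^o_d(q)=\sum_{\la_1\ge\dots\ge\la_d\ge0}q^{|\la|}\prod_{i=1}^df(x_i)R(x_i),\qquad x_i=\la_i+g(d-i)-\mu_o.
\end{align}
\end{thm}
\begin{proof}
Let $\mc T=\Tr_W(q^{|\la|}\,\cdot\,)\otimes\tau$. Applying the annihilation operators in $\mc L_a$ to $\mc X_a$, we obtain
\begin{align}\label{conv}
G^o_d(q)\Psi(s)=\mc T(\hat{\mc X}_0\cdots\hat{\mc X}_{r-1}),\qquad
\hat{\mc X}_a=\exp\Bigl(\sum_{k>0}\frac{b^a_{-k}}k\ad\hat p_k\Bigr)\hat\Gamma_a,
\end{align}
where $\hat p_k=p_k\otimes1+1\otimes p_k$.

There is a unique operator $J=\sum_IF_I\otimes\xi_I$ such that $F_\emptyset=1$, $F_I$ lowers $|\la|$ by $|I|$, and
\begin{align*}
\hat HJ=J(H\otimes1+1\otimes H).
\end{align*}
Indeed, this equation is a recursion in $|I|$. Its denominators are $\sum_{j\in I}(2s_j+1)+\sum(x'_i)^2-\sum x_i^2$, where $x'$ is at bounded distance from $x$. They lie in finitely many cosets of $\Z$ and do not vanish, by our assumption. Thus each $F_I$ is a band matrix with bounded entries.

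By Lemma \ref{kernel}, $J^{-1}\hat\Gamma_aJ$ commutes with $H\otimes1+1\otimes H$. Since the same denominators are non-zero, it equals its diagonal part:
\begin{align}\label{JG}
J^{-1}\hat\Gamma_aJ=\Gamma_a\otimes\Gamma_a.
\end{align}

We claim that $J^{-1}\hat p_kJ$ is the operator $p_k$ defined by \eqref{pieri} in $d+N$ variables, with weights $(x,s)$. This is a rational identity, so it suffices to check it on a Jack polynomial $P_{(\la,\sigma)}(z,t)$ with large gaps between the parts. By the branching rule, this polynomial equals $P_\la(z)P_\sigma(t)$ plus terms involving $P_{\sigma'}(t)$ with $\sigma'\supsetneq\sigma$. Its product with $\prod z_i^{gN}\prod(1-t_j/z_i)^g$ is an eigenvector of $\hat H$. So, in the quotient $W\otimes U$, this product is $J$ applied to its leading term. The claim is now the Pieri rule for $P_{(\la,\sigma)}$.

For $X\in\operatorname{End}W\otimes\mc O\mathbf G$ we have $\mc T(JX)=\mc T(XJ)$. Indeed, moving $F_I$ around the trace costs $q^{-|I|}$, and moving $\xi_I$ around $\tau$ costs $q^{|I|}$, by Lemma \ref{cyclic}. For the $X$ which occur here all sums converge absolutely: they are band matrices of polynomial growth, supported on $\la_d\ge-C$.

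We may therefore conjugate all factors in \eqref{conv} by $J$. After that, no factor lowers $|\la|$. So only those terms of $J^{-1}\hat p_kJ$ which leave $x$ unchanged contribute to the trace. By \eqref{pieri}, they are obtained from $1\otimes p_k$ by the substitution $\xi_j\mapsto\xi_j\prod_i\rho(x_i-s_j)$. Under $\tau$ every $\xi_j$ occurs exactly once, which gives the factor $\prod_iR(x_i)$. The operators \eqref{JG} give $\prod_if(x_i)$, which vanishes if $\la_d<0$.
\end{proof}

\section{Differential operators from Bethe roots}\label{ode sec}
In this section $s(q)$ is one of the solutions of Proposition \ref{solutions}. We write $Q_q(x)=\prod(x-s_j(q))$ and $Q=Q_1$. The functions $R$ and $\La^o_d=\La^o_d(1)$ refer to $Q$.

\subsection{The Darboux transformation}
We start with a rigidity statement.

\begin{lem}\label{rigid}
Let $C(x)=\prod(x-c_i)$, where $1$, $\e$ and the $c_i-c_1$ $(i>1)$ are linearly independent over $\Q$. Let $\sigma(x)=1+k/x+\cdots$ be a rational function with $k\in\Z$. If $\tilde C(x)=C(x)\sigma(x+\e)/\sigma(x)$ is a polynomial, then $\sigma=1$.
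\end{lem}
\begin{proof}
Each coset of $\e\Z$ contains as many zeros of $\tilde C$ as of $C$. So the zeros of $\tilde C$ are $c_i+j_i\e$ with $j_i\in\Z$. Expansion at infinity gives $\sum j_i=0$ and $2\sum c_ij_i+\e\sum j_i^2=2k$. Hence all $j_i$ vanish. Then $\sigma$ is periodic, so it is constant.
\end{proof}

\begin{prop}\label{darboux}
Let $\mc M=A(\theta)Q(\theta)-yB(\theta)Q(\theta-1)$. There are an operator $L$ of the form \eqref{L}, with $\deg P=N$, and a monic differential operator $D$ of order $N$, such that
\begin{align}\label{DML}
D\mc M=LD',\qquad D'=y^{-g}Dy^gQ(\theta-g).
\end{align}
The coefficients of $D$ are rational and regular at $0$ and $\infty$, and $D|_{y=0}=Q(\theta-g)$.
\end{prop}
\begin{proof}
First take a generic $q\ne1$, and define $\mc M_q$ using $Q_q$. For each zero $s$ of $Q_q$ put
\begin{align*}
w_s&=y^s\bigl(A(s+1)Q_q(s+1)+B(s)Q_q(s-1)\,y\bigr),\\
v_s&=y^{s+g}\bigl(A(s+g)Q_q(s+g)-B(s+g)Q_q(s+g-1)\,y\bigr).
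\end{align*}
Then $\mc M_qw_s=0$ and $\mc M_qy^{s+g}=v_s$. Equation \eqref{BAE} says exactly that $y^gq^\theta Q_q(\theta-g)w_s$ is proportional to $v_s$.

Let $D_q$ be the monic operator whose kernel is spanned by the $v_s$. The monic operator
\begin{align*}
D_q'=q^{-\theta}y^{-g}D_q\,y^gq^\theta\,Q_q(\theta-g)
\end{align*}
has order $2N$. It kills the functions $y^{s+g}$ and $w_s$, which are independent by admissibility. The operator $D_q\mc M_q$ kills them too. Hence it is right divisible by $D_q'$.

The space $\ker D_q$ lies in the kernel of $Q_q(\theta-g)Q_q(\theta-g-1)$. This operator has constant coefficients, which converge as $q\to1$. So, along a sequence, $\ker D_q$ converges to an $N$-dimensional space of linear combinations of functions $y^c(\log y)^i$. Let $D$ be the monic operator with this kernel.

The maximal minors of the matrix $(\theta^iv_s)_{0\le i\le N}$ are $y^{\sum(s+g)}$ times polynomials of degree at most $N$. This persists in the limit. In particular, the Wronskian of $\ker D$ is $y^{\sum(s+g)}P(y)$ with $P\ne0$ and $\deg P\le N$. The coefficients of $D$ are rational. By Fuchs' criterion they are regular at $0$ and $\infty$. Divisibility passes to the limit, and we get \eqref{DML} with a monic $L$ of order $m$.

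It remains to determine the form of $L$. Consider the pseudodifferential operator
\begin{align*}
\mathsf K(y,\theta)=D\,Q(\theta-g)^{-1}=1+k_1(y)\theta^{-1}+\cdots,\qquad k_1=-\theta\log P.
\end{align*}
Equation \eqref{DML} becomes
\begin{align}\label{KL}
\mathsf K(y,\theta)\Bigl(A(\theta)-yB(\theta)\frac{Q(\theta+1-g)Q(\theta-1)}{Q(\theta)Q(\theta-g)}\Bigr)=L\,\mathsf K(y,\theta+g).
\end{align}
The fraction is $1+O(\theta^{-2})$. Comparing the three top orders gives \eqref{L}, with $v_{m-2}=-m\theta(k_1)+gk_1$. It also follows from \eqref{KL} that the coefficients of $L$ are regular at $0$, are $O(y)$ at $\infty$, and have no other poles than the zeros of $P$.

At $y=0$, \eqref{KL} gives $L|_{y=0}=A(\theta)\mathsf K(0,\theta)/\mathsf K(0,\theta+g)$. Apply Lemma \ref{rigid} with $\e=-g$. We obtain $\mathsf K(0,\theta)=1$. Thus $P(0)\ne0$, $v_i(0)=0$ and $D|_{y=0}=Q(\theta-g)$.

At infinity, \eqref{KL} gives
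\begin{align*}
-\lim_{y\to\infty}\frac Ly=B(\theta)\frac{\sigma(\theta+1-g)}{\sigma(\theta)},\qquad
\sigma(\theta)=\frac{\mathsf K(\infty,\theta+g)Q(\theta)}{Q(\theta-1)}.
\end{align*}
Here $\sigma=1+(N-\deg P)/\theta+\cdots$. By Lemma \ref{rigid}, $\sigma=1$. So $\deg P=N$ and the $v_i$ are bounded.
\end{proof}

\subsection{Connection coefficients}
We now recognize the sums \eqref{eig} in the solutions of $L\psi=Ey^g\psi$.

\begin{prop}\label{conn}
The operator $L$ is monodromy free, and $\mathsf D_{L,o}(E)=\sum_d\La^o_dE^d$.
\end{prop}
\begin{proof}
For $x=j+dg-\mu_o$ with $j\ge0$, let $\La_d(x)$ be the part of the sum $\La^o_d$ with $\la_1\le j$. Put $\La_0(x)=1$ for $j\ge0$, and $\La_d(x)=0$ for $j<0$. For $d\ge1$,
\begin{align}\label{rec}
\La_d(x)-\La_d(x-1)=f(x-g)R(x-g)\La_{d-1}(x-g).
\end{align}
By Proposition \ref{solutions}(d), all terms are finite. Since $f(x)R(x)=O(x^{-\eta})$, we have
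\begin{align}\label{bound}
|\La_d(x)|\le C^d(d!)^{1-\eta}.
\end{align}
Define
\begin{align*}
\chi_o=\sum_{d,x}E^d\La_d(x)\,\mathsf c(x)\,y^x,\qquad
\mathsf c(x)=\frac{\prod_{a\ \rm odd}\Gamma(x+\mu_a+\frac12)}{Q(x)Q(x-1)\prod_{a\ \rm even}\Gamma(x+\mu_a+1)}.
\end{align*}
As $m>n$, this series converges for all $E$ and $\log y$. We have
\begin{align*}
A(x)Q(x)\mathsf c(x)&=B(x-1)Q(x-2)\mathsf c(x-1),\\
A(x)Q(x)\mathsf c(x)f(x-g)R(x-g)&=Q(x-2g)\mathsf c(x-g).
\end{align*}
Together with \eqref{rec} and $A(-\mu_o)=0$, these give
\begin{align*}
\mc M\chi_o=Ey^gQ(\theta-g)\chi_o.
\end{align*}
Apply $D$ and use \eqref{DML}. We find $LD'\chi_o=Ey^gD'\chi_o$. The leading coefficient of $D'\chi_o$ at $y=0$ is $Q(x)Q(x-g)\mathsf c(x)$ at $x=-\mu_o$. It is non-zero and independent of $E$. Hence $\psi_o$ is a constant multiple of $D'\chi_o$. The $m$ solutions $\psi_o$ are independent and meromorphic, so $L$ is monodromy free.

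Put $\nu=m-n$ and $\zeta=x+\mu_o$. Then $\mathsf c(x)\sim\zeta^\beta\,\Gamma(\zeta+1)^{-\nu}$ for some $\beta\in\C$. As $y\to+\infty$, the positive weights $y^\zeta\Gamma(\zeta+1)^{-\nu}$ concentrate at $\zeta\sim y^{1/\nu}$, in a window of growing width. Their sum over a progression of step $1$ is asymptotically independent of the progression. Using \eqref{bound} for dominated convergence in $d$, we obtain
\begin{align*}
\frac{\theta^i\chi_o(y;E)}{y^{i/\nu}\chi_o(y;0)}\longrightarrow\sum_d\La^o_dE^d\qquad(i\ge0).
\end{align*}
The operator $D'$ is monic and its coefficients are bounded at infinity. So its top term dominates, and the formula for $\mathsf D_{L,o}$ follows. By \eqref{bound}, the sum is entire.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The operator $(1-q)\mathbf H(q)$ on $V_N$ is holomorphic at $q=1$. Its value there is
\begin{align*}
-2\sum_kY_k\Pi_k,\qquad Y_k=\sum_a(1-\ka_a)b^a_{-k}.
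\end{align*}
Since $[\Pi_k,Y_k]=k\eta\ne0$, this value is semisimple with kernel $\F_N$. Let $\mc V_q$ be the spectral subspace of $(1-q)\mathbf H(q)$ for the eigenvalues near $0$. It has dimension $\dim\F_N$ and tends to $\F_N$.

Let $q$ increase to $1$, avoiding a countable set. By Proposition \ref{solutions}(a),(b), Proposition \ref{Hprop} and Theorem \ref{bethe} apply to each of the $\dim\F_N$ solutions $s(q)$. The roots are bounded, so the vectors $\Psi(s(q))$ lie in $\mc V_q$. By (c), their eigenvalues under $\mathbf H(q)$ are distinct. So they form a basis of $\mc V_q$ in which all $G^o_d(q)$ are diagonal.

Along a subsequence, the complete flag defined by this basis converges to a flag in $\F_N$. By continuity, the operators $G^o_d(1)$ commute on $\F_N$ and preserve this flag. Their diagonal entries are the limits of \eqref{eig}. By (d) and dominated convergence, these limits are the $\La^o_d$. Propositions \ref{trace} and \ref{conn} complete the proof.\qed

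\medskip

For $N=0$ we have $Q=1$, and both sides are the explicit series $\sum_d\La^o_dE^d$. By continuity, the vacuum identity therefore holds for all $0<g<1$, provided that $\mu_a-\mu_o\notin\frac12\Z+g\Z$ for $a\ne o$.

\appendix
\section{Solutions of the Bethe equations}\label{app}
In this appendix we construct the solutions used above. They are obtained by deforming strings.

\begin{prop}\label{solutions}
There are $\dim\F_N$ solutions $s(q)$ of \eqref{BAE}, algebraic in $q$ and given by Puiseux series in $1-q$ without negative powers, with the following properties.
\begin{enumerate}
\item[(a)] They are admissible for all but finitely many $q$.
\item[(b)] For non-empty $I$, the sum $\sum_{j\in I}s_j(q)$ is not constant.
\item[(c)] The functions $\sum_js_j(q)$ are pairwise distinct.
\item[(d)] For even $o$, we have $s_j(1)+\mu_o\notin\Z+g\Z$.
\end{enumerate}
\end{prop}
\begin{proof}
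The statement is preserved when an automorphism of $\C$ is applied to the parameters and to the coefficients of the series. It is also invariant under translation. So it is enough to prove it for one algebraically independent choice of parameters, and we may take $g$ large.

Put $\e=1/g$, $\sigma_j=s_j/g$ and $\tilde u_a=u_a/g$, and keep the $\tilde u_a$ fixed. In these variables
\begin{gather*}
S=\frac{\sigma-\e}{\sigma+\e}\cdot\frac{\sigma-1+\e}{\sigma-1}\cdot\frac{\sigma+1}{\sigma+1-\e},\\
\phi\big|_{\e=0}=\frac{\Phi(\sigma+1)}{\Phi(\sigma)},\qquad
\Phi(\sigma)=\frac{\prod_{a\ \rm even}(\sigma+\tilde u_a)}{\prod_{a\ \rm odd}(\sigma+\tilde u_a-1)}.
\end{gather*}

{\it Step 1: positions of strings.} Let $c_{k,1}(q),\dots,c_{k,r}(q)$ be the roots of
\begin{align}\label{centre}
q^k\Phi(c+k)=\Phi(c).
\end{align}
We claim that no non-trivial rational linear combination of the $c_{k,i}$ is constant in $q$. Continue such a combination to $q=0$. There $c_{k,i}=z_{k,i}+\varrho_{k,i}q^k+O(q^{2k})$, where $z_{k,i}$ and $\varrho_{k,i}$ are the poles and residues of $\Phi(c+k)/\Phi(c)$. For the least $k$ which occurs, we get a relation $\sum_in_i\varrho_{k,i}=0$, identically in $\tilde u$. When two poles collide, their residues blow up and their sum stays finite. So all $n_i$ are equal. But $\sum_i\varrho_{k,i}=k(m-n)\ne0$. This proves the claim.

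At $q=1$, equation \eqref{centre} drops to degree $r-1$. So exactly $r-1$ roots, say those with $i<r$, stay bounded as $q\to1$. None of the functions $c_{k,i}(1)+\tilde u_a$ is constant in $\tilde u$, as one sees by substituting in \eqref{centre} and varying another $\tilde u_b$. We choose $\tilde u$ so that none of them is real for $k\le N$.

{\it Step 2: deformation.} Fix a generic $q$. Choose multiplicities $m_{k,i}$, $i<r$, with $\sum km_{k,i}=N$. There are $\dim\F_N$ such choices. For each $(k,i)$, take $m_{k,i}$ strings $\sigma_0,\dots,\sigma_{k-1}$ of the form
\begin{align*}
\sigma_0=c+\sqrt\e\,y_\alpha,\qquad \sigma_{j}-\sigma_{j-1}=1+\e\,\eta_{\alpha,j},\qquad c=c_{k,i},
\end{align*}
where $\alpha$ labels the strings. By Step 1, strings with different $(k,i)$ contribute $1+O(\e)$ to each other's equations.

For $0<j<k$, the product of the equations of the first $j$ roots of a string becomes, at $\e=0$,
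\begin{align*}
1+\eta_{\alpha,j}^{-1}=q^j\Phi(c+j)/\Phi(c).
\end{align*}
By Step 1 the right side is not $0$, $1$ or $\infty$. This determines $\eta_{\alpha,j}\ne0,-1$.

In the product of all $k$ equations, the factors internal to the string cancel. Another string of the same type contributes $1-2\sqrt\e/(y_\alpha-y_\beta)+O(\e)$. So the terms of order $\sqrt\e$ give
\begin{align*}
F'(c)\,y_\alpha=\sum_{\beta\ne\alpha}\frac2{y_\alpha-y_\beta},\qquad F(c)=\log\frac{\Phi(c+k)}{\Phi(c)},
\end{align*}
where $F'(c)\ne0$ for generic $q$. These are Stieltjes' equations, solved by the rescaled zeros of a Hermite polynomial. Their Jacobian is $F'(c)$ times a positive definite matrix.

The implicit function theorem now gives a solution of \eqref{BAE}, holomorphic in $(q,\sqrt\e)$. For small $\e\ne0$ it is admissible. It satisfies (b) and (c), because these hold at $\e=0$ by Step 1.

{\it Step 3: a gap.} For every sufficiently large $T$ there is a neighbourhood of $(q,\e)=(1,0)$ over which no admissible solution has a root with $T\le|\sigma|\le2T$. Suppose not. Take counterexamples with $T\to\infty$, $|q-1|\le T^{-2}$ and $\e\to0$. We may assume that every $\sigma_j/T$ converges in $\mathbb P^1$, one of them to $\xi\ne0,\infty$. Multiply the equations of the $k$ roots with this limit. The factors $S$ among them cancel, and the other factors $S$ are $1+O(T^{-2})$. We get
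\begin{align*}
1=1+\frac{k(m-n)}{T\xi}+o(T^{-1}),
\end{align*}
which is absurd.

{\it Step 4: the limit $q\to1$.} Let $\mc Z$ be the closure of the set of triples $(q,\e,\prod(\sigma-\sigma_j))$ given by admissible solutions. It is an algebraic variety. Take $T$ larger than all roots of our strings at $q=1$. By Step 3, over a small bidisc around $(1,0)$, the part $\mc Z_T$ where all $|\sigma_j|\le T$ is open and closed in $\mc Z$, and proper over the bidisc. Its fibre over $(1,0)$ is a compact analytic subset of $\C^N$, hence finite. This fibre contains the limits of the string polynomials.

Surround the points of this fibre by small balls with disjoint closures. We may assume that, in the closed balls around the string polynomials, no $\sigma_j+\tilde u_a$ is real. Shrink the bidisc so that $\mc Z_T$ lies in the union of the balls.

Apply Step 2 at a generic $q_0$ close to $1$, with a small real $\e$ transcendental over $\Q(\tilde u)$. Continue all the solutions along one path from $q_0$ to $1$. Each of them stays in its ball. So it is bounded, and it satisfies (d), since $g$ is real. Properties (a)--(c) are preserved by analytic continuation.
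\end{proof}

\end{document}
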